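\documentclass{amsart}
\usepackage[margin=1.2in]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{chunk}[thm]{}
\newtheorem{ques}[thm]{Question}
\numberwithin{equation}{thm}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\RHom}{RHom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\HH}{HH}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\coker}{coker}
\newcommand{\fm}{\mathfrak m}
\newcommand{\fd}{\mathfrak d}
\newcommand{\fs}{\mathfrak s}
\newcommand{\fB}{\mathfrak B}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cC}{\mathcal C}
\newcommand{\ot}{\otimes}

\begin{document}

\title[The commutative Auslander--Reiten conjecture]{The Auslander--Reiten conjecture fails\\ for commutative local rings}
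\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that there are a commutative Artinian local $\mathbb C$-algebra $R$ and a finitely generated nonfree $R$-module $M$ such that $\Ext^i_R(M,M\oplus R)=0$ for all $i\geq1$. This disproves the Auslander--Reiten conjecture for commutative rings. The earlier counterexamples to the conjecture are noncommutative, and our construction does not use them.

The Betti numbers of $M$ form a geometric progression, and $M$ has infinite reducing projective dimension.
\end{abstract}

\maketitle

\section{Introduction}

Throughout $k=\mathbb C$, and unadorned tensor products are taken over $k$. Rings are commutative and Noetherian, and modules are finitely generated, unless we say otherwise. A property holds for a \emph{very general} point of an irreducible variety if it holds outside countably many proper closed subsets.

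A basic problem on local rings is to decide which consequences of finite projective dimension follow from the vanishing of Ext or Tor alone. For example, Celikbas-Kobayashi-Laverty-Matsui \cite{CKLM} established the depth formula for Tor-independent modules over a Cohen--Macaulay ring when one of them has finite reducing projective dimension. Some hypothesis of this kind is needed: Jorgensen-\c Sega \cite{JS} disproved Auslander's conjecture on the vanishing of Ext, and Kimura-Lyle-Otake-Takahashi \cite{KLOT} showed that the depth formula can fail. These examples left untouched the best known statement of the subject, the \emph{Auslander--Reiten conjecture}:
\[
\Ext^i_R(M,M\oplus R)=0\ \text{ for all } i\geq1\quad\Longrightarrow\quad M\text{ is projective.}
\]
It was posed for Artin algebras in \cite{AR} and for commutative rings in \cite{ADS}. It holds for complete intersections \cite{ADS}, for local rings with $\fm^3=0$ \cite{HSV}, for rings satisfying Auslander's condition \cite{CH}, and for normal rings \cite{Ki}; see also \cite{Ar,HL,Ly}. For Artin algebras it was recently refuted:

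\begin{thm}[OpenAI \cite{OA}]
There are a finite-dimensional algebra $\Lambda$ over $\mathbb F_2(q,H_1,H_2)$ and a finite-dimensional nonprojective $\Lambda$-module $Z$ such that $\Ext^i_\Lambda(Z,Z\oplus\Lambda)=0$ for all $i\geq1$.
\end{thm}

That algebra is not commutative. As far as we know the commutative case has remained open, and the known graded counterexamples to the Huneke--Wiegand conjecture \cite{CGI,Ph} cannot settle it; see \cite{Ly}. We prove the following.

\begin{thm}\label{intro}
There are a commutative Artinian local $k$-algebra $(R,\fm)$ with $\fm^8=0$ and a nonfree $R$-module $M$ such that $\Ext^i_R(M,M\oplus R)=0$ for all $i\geq1$.
\end{thm}

We begin with the generic deformation of $k[x_1,\dots,x_\lambda]/(x)^2$, for large $\lambda$, together with a generic deformation of the module $k^n$. Its higher Ext groups vanish in low degrees of the base ring. After the base is truncated, all Ext classes therefore come from a small square-zero ideal. We cancel them by forming a trivial extension and then a quotient. Three things have to be checked: the dimensions match in every cohomological degree, a finite construction cancels infinitely many degrees at once, and the classes which this creates in $\Ext^1$ can also be removed. The parameters are chosen very generally, so we obtain no explicit equations.

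We borrow several techniques. Computing stable cohomology by invariant theory goes back to \cite{LQ,Pr}; for derivations of free algebras see Dotsenko \cite{Do}. We also use the Noetherian property of FI-modules \cite{CEFN}, Cohn's linearization of rational expressions \cite{Co}, and the Dirac operator of \cite{GP}.

Section 2 sets up the construction and states two auxiliary results, \ref{A} and \ref{B}. Section 3 deduces Theorem \ref{intro} from them, Section 4 gives some consequences, and Section 5 proves the auxiliary results.

\section{Definitions and preliminary results}

\begin{chunk}(\textbf{Words})
Let $V$ have as a basis the \emph{letters} $1,\dots,\lambda$, and let $T$ be its tensor algebra, with the words as an orthonormal basis. Set $U=k^n$ and $W=U\ot T$. We call $n$ the \emph{level}. For a letter $a$, define operators on $T$, and hence on $W$, by
\[
\xi_a(w)=aw,\qquad \eta_a(w)=(-1)^{|w|+1}wa.
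\]
Each $\xi_a$ anticommutes with each $\eta_b$. Let $\fd$ be the space of odd derivations $D_\mu$ of $T$ given by $D_\mu(c)=\sum\mu^c_{ab}\,ab$, where $\mu^c_{ab}=\mu^c_{ba}$.
\end{chunk}

\begin{chunk}(\textbf{Pairs})
A \emph{pair} $(R,d)$ consists of a local or connected graded $k$-algebra $(R,\fm)$ and an element $d\in\End^1(W)\ot\fm$ with $d^2=0$. Here $\End^1$ denotes operators of degree one. Let $F$ be the degreewise $R$-dual of the complex $(W\ot R,d)$, and set $M=\mathrm H_0(F)$. An $R$-module $N$ is \emph{admissible} if $\mathrm H_{>0}(F\ot_RN)=0$. Set
\[
r^i(N)=\mathrm H^i(W\ot N),\qquad t^i(N)=\mathrm H^i(W\ot M\ot_RN).
\]
These depend only on $N$ and the action of $d$. We write $\Theta$ for either of $r,t$. Short exact sequences of admissible modules give long exact sequences for $\Theta$. If $R$ is admissible, then $F$ is a minimal free resolution of $M$, so $r^i(R)=\Ext^i_R(M,R)$ and $t^i(R)=\Ext^i_R(M,M)$.
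\end{chunk}

\begin{chunk}(\textbf{Families})
A \emph{family} consists of a standard graded $k$-algebra $B$ and the following data:
\begin{enumerate}[\rm(i)]
\item a commutative associative algebra $A_B=B\oplus\bigoplus_aBx_a$ with $x_ax_b=\sum\mu^c_{ab}x_c$ and $\mu^c_{ab}\in B_1$;
\item an $A_B$-module $M=U^*\ot B$ on which $x_a$ acts by the transpose of some $Y_a\in\End(U)\ot B_1$.
\end{enumerate}
It gives the pair $(A_B,d)$ with $d=\sum\xi_ax_a-D_\mu+\sum Y_a\eta_a$, for which $F$ is the normalized bar resolution of $M$. Every family of level $n$ is a base change of the \emph{universal} one, whose base $\fB$ is generated by indeterminate entries of $\mu$ and the $Y_a$. Thus $\fB_1^*=\fd\oplus(\End(U)\ot V)$.

For a $B$-module $G$, the module $[G]=A_B\ot_BG$ is admissible. Set $P=[k]=k[x]/(x)^2$ and $E^i=\Theta^i(P)$, and identify the span of the $x_a$ with $V^*$. Then
\[
t^i(P)=\Hom(U,W_i),\qquad r^i(P)=\coker(W_{i-1}\to W_i\ot V^*).
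\]
Set $\fs=(V\ot V^*)/k$. For $i\geq1$, splitting off the first letter gives $r^i(P)=\fs\ot W_{i-1}$. So $\dim E^i=g^i$ for $i\geq1$, where for all $i\in\mathbb Z$ we set $g^i=n^2\lambda^i$ for $t$, and $g^i=n(\lambda^2-1)\lambda^{i-1}$ for $r$.

The space $\Theta([G])$ is the cohomology of a complex $E\ot G$ whose differential is linear in $B_1$. For $t$ this is the definition. For $r$ it holds because $W\ot[G]$ is the cone of an injective map $(W\ot G)[-1]\to W\ot V^*\ot G$. The coefficient of the differential at $\ell\in\fB_1^*$ is an operator $\partial_\ell\colon E^{i-1}\to E^i$. For $t$ we have
\[
\partial_{Y\ot c}(\varphi)=\xi_c\varphi Y+Y\eta_c\varphi,\qquad \partial_D(\varphi)=-D\varphi.
\]
For $r$ and $i\geq2$ we have $\partial_{Y\ot c}=-1\ot Y\eta_c$, and for $D=D_\mu$,
\begin{equation}\label{rD}
\partial_D\big((b\ot x_e)\ot w\big)=(b\ot x_e)\ot Dw-\sum_{a,c}\mu^b_{ac}(a\ot x_e)\ot\xi_cw+\sum_{a,c}\mu^c_{ae}(a\ot x_c)\ot\xi_bw.
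\end{equation}
We say that $E^i\ot G_q$ lies in \emph{degree} $i$ and \emph{position} $q$. A family is \emph{deep} if, for both $r$ and $t$, the complex $E\ot B$ has no cohomology in degrees $\geq1$ and positions $\leq8$.
\end{chunk}

\begin{chunk}(\textbf{Pieces})\label{pieces}
A \emph{piece} is a graded $\fB$-module $G$ of finite length, with a subspace $G'$ killed by $\fB_+$, such that:
\begin{enumerate}[\rm(i)]
\item $E^i\ot G'\to\Theta^i([G])$ is surjective for all $i\geq1$;
\item for $i\gg0$ this map begins a finite resolution by finite sums of spaces $E^{i-j}$ with $j\geq0$, whose maps are matrices of polynomials in the $\partial_\ell$ that do not depend on $i$ or $\Theta$.
\end{enumerate}
We call $[G']$, which is a sum of copies of $P$, the \emph{rim} of $[G]$. By (ii) there is a rational number $\nu$, the \emph{rank}, such that the \emph{defects}
\[
\delta^i_\Theta=\dim\Theta^i([G])-\nu g^{i-1}
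\]
vanish for $i\gg0$. We consider $\delta_t^i$ for $i\geq1$ and $\delta_r^i$ for $i\geq2$.

Replacing $U$ by $U\ot k^m$ turns $G$ into a piece of level $nm$. This tensors $t$ with $\End(k^m)$ and $r$ with $k^m$, and it does not change $\nu$.
\end{chunk}

Here is the first auxiliary result.

\begin{chunk}\label{A}
There are integers $\lambda\geq36$ with $6\mid\lambda$, and $n_*\geq\lambda+\dim\fd$, such that the following hold at every level $n$ divisible by $n_*$.
\begin{enumerate}[\rm(i)]
\item The universal family is deep. In particular $\fB_{\leq6}=\fB/\fB_{\geq7}$ is a piece, with rim $[\fB_6]$.
\item There is a piece $G$ with $\fB_6G=0$ such that $\fB_{\leq6}\oplus G$ has integer rank and no defects in degrees $\geq2$.
\item There is a piece $G$ with $\fB_6G=0$, integer rank, no defects in degrees $\geq2$, and $\delta^1_t<0$.
\end{enumerate}
We fix such $\lambda$ and $n_*$, and use only such levels.
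\end{chunk}

\begin{chunk}(\textbf{Blocks})\label{blocks}
Let $X\in\GL(U\ot V)$. Write $X(u\ot a)=\sum_cX_{ac}u\ot c$ and $\theta_a=\sum_cX_{ac}\eta_c$. Consider the pair
\[
\Pi=k[x,y]/\big((x)^2+(y)^2\big),\qquad d=\sum\xi_ax_a+\sum\theta_ay_a.
\]
It comes from a family over $k[y]/(y)^2$. We have $P=\Pi/(y)$, and we set $Q=\Pi/(x)$. Multiplication gives maps $y_a\colon P\to\Pi$ and $x_b\colon Q\to\Pi$. On $t^i(P)=t^i(Q)=\Hom(U,W_i)$ they are related by
\begin{equation}\label{xy}
x_b(\varphi)=\sum_ay_a(\varphi X_{ab}).
\end{equation}

The roles of $\xi$ and $\theta$ can be exchanged. Define an automorphism $\Psi$ of $W$ by
\[
\Psi(\xi_{a_1}\cdots\xi_{a_j}u)=\theta_{a_1}\cdots\theta_{a_j}u\qquad(u\in U),
\]
and let $N^X$ denote $N$ with $d$ replaced by $\Psi d\Psi^{-1}$. Then $P^X=Q$. The operator $\Psi^{-1}\xi_b\Psi$ anticommutes with all $\xi_a$, so it has the form $\sum X'_{bc}\eta_c$. Hence $\Pi$ is also a quotient of $[\fB]^X$. Let $\partial^X_\ell$ be the operators on $\Theta(Q)$ obtained from $\partial_\ell$ by transport along $\Psi$, and let $\partial^X_b$ be the one for $\ell=\sum_c X'_{bc}\ot c$. Consider the condition:
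\begin{equation}\label{star}
(\partial_1^X,\partial_2^X)\colon\Theta^i(Q)\to\Theta^{i+1}(Q)^2\ \text{ is injective.}
\end{equation}
For $r$ it holds for all $i\geq1$: splitting off one $\theta$ gives $r^i(Q)=\fs\ot W_{i-1}$, on which $\partial^X_b=-1\ot\xi_b$. For $t$, the kernel consists of the degree $i$ endomorphisms of $W$ that graded-commute with $\xi_1$, $\xi_2$ and all $\theta_a$. We use the following observation.

\emph{A homogeneous map $\varphi\colon T_{\geq1}\to T$ that increases length and commutes up to sign with $\xi_1$, $\xi_2$ and all $\eta_a$ is zero.} Indeed, write $a,b$ for the first two letters. From $a\varphi(a)=\pm\varphi(a)a$ we see that $\varphi(a)$ is a multiple of a power of $a$, and likewise for $b$. Then $a\varphi(b)=\pm\varphi(a)b$ forces $\varphi(a)=0$, and so $a\varphi(w)=\pm\varphi(a)w=0$ for all $w$.

Thus \eqref{star} holds for all $i\geq1$ when $X=1$, and hence for very general $X$. In that case $\Theta^i(\Pi)$ has no classes in position zero, so for $i\geq1$
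\begin{equation}\label{Pi}
\Theta^i(\Pi)=\coker\big(\Theta^{i-1}(P)\to\Theta^i(P)^\lambda\big)=\coker\big(\Theta^{i-1}(Q)\to\Theta^i(Q)^\lambda\big),
\end{equation}
and both maps are injective for $i\geq2$. Moreover, for general $X$, the common kernel of all $\partial^X_b$ is zero on $r^0(Q)$, as one checks at $X=1$. On $t^0(Q)$ it is the commutant of the $X_{ac}$, which for general $X$ consists of the scalars.

From now on we use two parameters $X_1,X_2$. The \emph{blocks} are the resulting modules $P,Q_1,Q_2,\Pi_1,\Pi_2$.
\end{chunk}

\begin{chunk}(\textbf{The core})\label{core}
The \emph{core} is the fiber product of pairs
\[
C=[\fB_{\leq6}]\times_{\Pi_2}[\fB_{\leq2}]^{X_2}.
\]
Its \emph{rim} is the ideal $[\fB_6]\oplus[\fB_2]^{X_2}$, a sum of copies of $P$ and $Q_2$. The kernel of $C\to[\fB_{\leq6}]$ is $[K]^{X_2}$, where $K=K_1\oplus\fB_2$ and $K_1\subseteq\fB_1$ has codimension $\lambda$.

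Let $X_2$ be very general. Then $E^i\ot K_1\to E^{i+1}\ot\fB_2$ is injective for $i\geq1$. Indeed, by \ref{A}(i) a cycle is the boundary of some $\varphi\in E^{i-1}$. This $\varphi$ is killed by all $\partial^{X_2}_b$ after transport, so it is zero or a scalar, and its boundary is zero. Since $[\fB_5\oplus\fB_6]$ is an ideal of $C$, the long exact sequence shows that $\Theta^i(C)$ is generated by the rim for $i\geq1$, and that
\[
\Theta^i(C)=\Theta^i([\fB_{\leq6}])\oplus\coker(E^{i-1}\ot K_1\to E^i\ot\fB_2)\quad\text{for }i\geq2.
\]
The same description holds for $i\gg0$ whenever $X_2$ satisfies \eqref{star} for $i\gg0$. In particular $C$ has the same defects as $\fB_{\leq6}$ in degrees $\geq2$, and their ranks differ by an integer.
\end{chunk}

\begin{chunk}(\textbf{Presentations})\label{pres}
A \emph{host} is a module $N=[G]$ or $N=C\oplus[G]$ of integer rank with no defects in degrees $\geq2$, where $G$ is a piece with $\fB_6G=0$. We allow $N=0$.

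Let $Y$ be the direct sum of $N$ and finitely many blocks. A \emph{standard map} from $P$, $Q_1$ or $Q_2$ to $Y$ is a linear combination of identity maps onto blocks or onto summands of the rim, and of the maps $y_a,x_b$ into blocks $\Pi_s$. An \emph{attachment} $f$ to $Y$ is a finite list of \emph{sources} of the following kinds:
\begin{enumerate}[\rm(i)]
\item a copy of $P$, $Q_1$ or $Q_2$ with a standard map to $Y$;
\item a \emph{cell} $P'$, given by a tensor $\sum\ell\ot u_\ell$, where $\ell\in\fB_1^*$ and $u_\ell\colon P\to Y$ is standard;
\item a \emph{cell} $Q'$, given in the same way with standard maps $u_\ell\colon Q_2\to Y$.
\end{enumerate}
Set $\Theta^i(P')=\Theta^{i-1}(P)$ and $\Theta^i(Q')=\Theta^{i-1}(Q_2)$. The cells map to $\Theta^i(Y)$ by $\sum u_\ell\partial_\ell$ and $\sum u_\ell\partial_\ell^{X_2}$. Together the sources give a linear map $\Theta^i(f)$ with target $\Theta^i(Y)$.

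Give $P,Q_1,Q_2$ rank $\lambda$, give $\Pi_1,\Pi_2$ rank $\lambda^2-1$, and give each cell rank $1$. We call $f$ a \emph{presentation} of $N$ if its sources and $Y$ have the same total rank. The \emph{shape} of $f$ is
\[
(\pi_1,q_1,p';\,\pi_2,q_2,q')\in\mathbb Z^6.
\]
Here $\pi_s$ counts the blocks $\Pi_s$, the numbers $p',q'$ count the cells, and $q_s$ is the number of sources $Q_s$ minus the number of blocks $Q_s$. Adding identity maps $P\to P$ or $Q_s\to Q_s$ changes neither the shape nor the kernel and cokernel of $\Theta^i(f)$. We do so tacitly, so that presentations of one shape have the same sources and blocks.

Such presentations, with $X_1,X_2$ varying as well, form an irreducible variety. On it $\dim\coker\Theta^i(f)$ is upper semicontinuous. Indeed, the cochains of $Y$ form vector bundles because $Y$ is admissible, and the cokernel is their cohomology modulo the images of finitely many algebraically varying cycles. For very general $f$ and $i\geq2$, the source and target of $\Theta^i(f)$ have equal dimension. So \emph{if $i\geq2$ and $\Theta^i(f)$ is surjective for one $f$, then it is bijective for very general $f$ of that shape}.
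\end{chunk}

The second auxiliary result produces presentations. Set $\gamma=(1,24,3\lambda-1;\,0,0,0)$.

\begin{chunk}\label{B}
Let $N$ be a host of rank $\nu$. There is a shape $\sigma$, with $q_2$ as large as we wish, such that the following hold for each sufficiently large integer $h$.
\begin{enumerate}[\rm(i)]
\item A very general presentation of $N$ of shape $\sigma+h\gamma$ is bijective on $r^i$ and $t^i$ for all $i\geq2$.
\item Assume $N=[G]$ and $\dim t^1(N)\leq(\nu-1)(n^2-1)$. Then there is a constant $J$ such that, at every level $nm$, some presentation $f$ of $N$ of shape $\sigma+h\gamma$ has a zero cell $P'$ and satisfies $\dim\coker t^1(f)\leq J$.
\end{enumerate}
\end{chunk}

\section{Main result}

In this section we assume \ref{A} and \ref{B} and prove Theorem \ref{intro}. We first explain how a presentation gives a ring.

\begin{lem}\label{ring}
Let $f$ be a presentation of a host $C\oplus[G]$. Assume $r^i(f)$ and $t^i(f)$ are bijective for all $i\geq2$, and $t^1(f)$ is surjective. Then there is an admissible Artinian local pair $(R,d)$ with $\fm^8=0$, $r^{\geq2}(R)=0$ and $t^{\geq1}(R)=0$.
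\end{lem}

\begin{proof}
Form $\widetilde Y$ from $Y$ by adding a summand $[\fB_{\leq1}]$ for each cell $P'$ and a summand $[\fB_{\leq1}]^{X_2}$ for each cell $Q'$. Let $L$ be the direct sum of the sources that are not cells and of the submodules $P\ot\fB_1$ and $Q_2\ot\fB_1$ of the new summands. The tensors defining the cells map these submodules to $Y$. Together with their inclusions and the given standard maps, this defines a $C$-linear map $L\to\widetilde Y$.

By \ref{A}(i), $\Theta^i([\fB_{\leq1}])$ is the cokernel of $E^{i-1}\to E^i\ot\fB_1$ for $i\geq1$, and this map is injective for $i\geq2$. Hence $\Theta^i(L)\to\Theta^i(\widetilde Y)$ is bijective for $i\geq2$, and $t^1(L)\to t^1(\widetilde Y)$ is surjective.

If $s$ is a nonzero element of the socle of $L$, then $W_2\ot s$ has nonzero image in $r^2(L)$. So $L\to\widetilde Y$ is injective. As $t^2(L)=W_2\ot(M\ot_CL)$, the map $M\ot_CL\to M\ot_C\widetilde Y$ is injective too. Therefore $R=\widetilde Y/L$ is admissible, and the long exact sequences give the required vanishing.

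Write $\widetilde Y=C\oplus N'$ and regard it as the trivial extension $C\ltimes N'$. The rim of $C$ annihilates $N'$, and $L$ is a $C$-submodule of the sum of this rim and $N'$. So $N'L=0$, and $L$ is a proper ideal. Thus $R$ is a commutative local $C$-algebra. Finally $\fm^8=0$, because $\fm_C^8=0$ and $\fm_C^7N'=0$.
\end{proof}

It remains to deal with $t^1$. Note that $t^1(P)=\End(U)\ot V$, and that $\partial_{Z\ot c}(\varphi)=[\varphi,Z]\ot c$ for $\varphi\in t^0(P)=\End(U)$. Call a presentation $f$ \emph{reachable} if $\coker t^1(f)$ is spanned by the images of $\mathfrak{sl}(U)\ot V$ under the standard maps $P\to Y$. As in \ref{pres}, this is an open condition.

\begin{lem}\label{reach}
Let $\sigma$ be a shape for a host $N$ such that $q_2$ is at least the number of copies of $Q_2$ in the rim. For all large $h$ there is a reachable presentation of shape $\sigma+h\gamma$ in which all cells are zero. The bound on $h$ depends only on $\sigma$, the rank of $N$ and the number of summands of its rim.
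\end{lem}

\begin{proof}
Take $X_1,X_2$ very general. Adding $\gamma$ adds one block $\Pi_1$, $24$ sources $Q_1$ and $\lambda-27$ sources $P$. So for large $h$ we have enough sources to do three things. We map a source identically onto each block $P,Q_1,Q_2$ and onto each summand of the rim. We attach $y_1,\dots,y_\lambda$ to each $\Pi_2$. We attach $x_1$ to each $\Pi_1$.

This kills $t^1$ of every summand of $Y$ other than the $\Pi_1$. Modulo the images of $\mathfrak{sl}(U)\ot V$, the space $t^1(\Pi_1)$ is $V^\lambda$. By \eqref{xy}, $x_1$ sends $\varphi\ot c$ to $(\operatorname{tr}(\varphi X_{a1})\,c)_a$. This map is onto, since the matrices $X_{a1}$ are linearly independent.
\end{proof}

\begin{lem}\label{gun}
Let $f$ be a reachable presentation with a zero cell $P'$. This cell can be changed so that $\coker t^1(f)$ either vanishes or loses at least $2n-2$ dimensions. The new presentation is reachable.
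\end{lem}

\begin{proof}
The possible cells give a vector space of maps $\End(U)\to\coker t^1(f)$. Choose a member $\alpha$ of maximal rank. Then every member sends $\ker\alpha$ into $\operatorname{im}\alpha$, since otherwise a small perturbation of $\alpha$ would have larger rank.

Suppose $\alpha$ is not onto, and let $\chi\neq0$ be a functional that vanishes on its image. By reachability there are a standard map $u$, a letter $c$ and a nonscalar matrix $Z_0$ such that $\chi(u(\varphi\ot c))=\operatorname{tr}(\varphi Z_0)$ for all $\varphi$. If $\varphi\in\ker\alpha$, then $\operatorname{tr}([\varphi,Z]Z_0)=0$ for all $Z$, so $\varphi$ commutes with $Z_0$. The centralizer of a nonscalar matrix has codimension at least $2n-2$, so $\alpha$ has rank at least $2n-2$. Reachability passes to quotients of the cokernel.
\end{proof}

The next result contains Theorem \ref{intro}.

\begin{thm}\label{main}
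There are a commutative Artinian local $k$-algebra $(R,\fm)$ with $\fm^8=0$, integers $b\geq1$ and $\lambda\geq2$, and an $R$-module $M$ with Betti numbers $b\lambda^i$ for $i\geq0$, such that $\Ext^i_R(M,M\oplus R)=0$ for all $i\geq1$.
\end{thm}

\begin{proof}
Take a piece as in \ref{A}(iii). Multiplying the level by $m$ multiplies $\delta^1_t$ by $m^2$ and fixes $\nu$, so at some level $n_0$ we have $\delta_t^1+\nu<0$. A direct sum $G_0$ of enough copies satisfies $\delta^1_t+\nu\leq1-n_0^2$. This is the hypothesis of \ref{B}(ii).

Choose a shape for $[G_0]$ to which \ref{B}(i), \ref{B}(ii) and Lemma \ref{reach} apply, and let $J$ be the resulting constant. Now fix a level $n=n_0m$ with $2n-2>J$. Tensoring with $k^m$ and using \ref{pres}, we see that \ref{B}(i) holds for this shape at level $n$. Among the presentations of this shape in which one fixed cell $P'$ is zero, a general one $f_0$ is reachable and has $\dim\coker t^1(f_0)\leq J$.

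At level $n$, choose $G_1$ as in \ref{A}(ii). Then $C\oplus[G_1]$ is a host by \ref{core}. Choose a shape for it to which \ref{B}(i) and Lemma \ref{reach} apply. Let $f_1$ be a general presentation of that shape, with the same general $X_1,X_2$ as $f_0$, and set $J_1=\dim\coker t^1(f_1)$.

Pick $s\geq J_1$, and consider the host $N=C\oplus[G_1\oplus G_0^s]$ with the sum of the chosen shapes. Direct sums of presentations show that a very general presentation of $N$ is bijective on $r^i$ and $t^i$ for all $i\geq2$.

The presentation $f_1\oplus f_0^s$ is reachable and has $s$ zero cells. Its cokernel on $t^1$ has dimension at most $J_1+sJ\leq s(2n-2)$. Applying Lemma \ref{gun} $s$ times gives a presentation that is surjective on $t^1$. Hence a very general presentation of $N$ satisfies all the hypotheses of Lemma \ref{ring}.

Let $(R,d)$ be the resulting pair, and let $M'=\mathrm H_0(F)$. It has Betti numbers $n\lambda^i$, and
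\[
\Ext_R^{\geq2}(M',R)=0=\Ext_R^{\geq1}(M',M').
\]
Let $M$ be its first syzygy, so that $0\to M\to R^n\to M'\to0$ is exact. For $i\geq1$ we have $\Ext^i_R(M,R)=\Ext^{i+1}_R(M',R)=0$. The group $\Ext^i_R(M,M)=\Ext^{i+1}_R(M',M)$ lies in an exact sequence between $\Ext^i_R(M',M')$ and $\Ext_R^{i+1}(M',R^n)$, so it vanishes as well.
\end{proof}

\section{Some corollaries and questions}

In this section $R$ and $M$ are as in Theorem \ref{main}.

\begin{cor}
In every Krull dimension there is a complete Cohen--Macaulay local ring with a nonfree maximal Cohen--Macaulay module that violates the Auslander--Reiten conjecture.
\end{cor}

\begin{proof}
Extend $M$ along the flat map $R\to R[\![z_1,\dots,z_d]\!]$.
\end{proof}

By Matlis duality, $M$ is Tor-independent of its own Matlis dual and of the canonical module. It nevertheless lies outside the class of modules studied in \cite{CKLM}.

\begin{cor}
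The module $M$ has infinite reducing projective dimension.
\end{cor}

\begin{proof}
Otherwise there are exact sequences $0\to K_{i-1}^{a_i}\to K_i\to\Omega^{n_i}K_{i-1}^{b_i}\to0$ with $a_i\geq1$, $K_0=M$ and some $K_s$ free. By induction $\Ext^{\geq1}_R(K_i,M)=0$ for all $i$. Hence every map $K_{i-1}^{a_i}\to M$ extends to $K_i$, and $M$ is a direct summand of each $K_i$. So $M$ is free, a contradiction.
\end{proof}

The argument of Auslander-Reiten \cite{AR} also gives a counterexample to the generalized Nakayama conjecture of a special form.

\begin{cor}
There is an $R$-module $G$ such that $\Lambda=\End_R(G)$ has exactly two simple right modules, and one of them, $S$, satisfies $\Ext_\Lambda^i(S,\Lambda)=0$ for all $i\geq0$.
\end{cor}

\begin{proof}
Let $G$ be the direct sum of $R$ and an indecomposable nonfree summand of $M$. Let $e\in\Lambda$ be the projection onto $R$, and let $S$ be the simple module with $Se=0$. Then $\Lambda\simeq\RHom_R(\Lambda e,G)$, so $\RHom_\Lambda(S,\Lambda)\simeq\RHom_R(Se,G)=0$.
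\end{proof}

Our construction does not decide the commutative versions of the two conjectures of Tachikawa.

\begin{ques}
Can the ring in Theorem \ref{intro} be chosen Gorenstein, with no bound on its Loewy length? Can the module be chosen to be the canonical module?
\end{ques}

\section{Proofs of \ref{A} and \ref{B}}

We use classical invariant theory in the following form; see \cite{Ko,Pr}. Consider mixed tensor powers of $V$ with a bounded number of factors, and let $\dim V$ be large. Each irreducible constituent occurs in a space of traceless tensors. The equivariant maps from such a space to a mixed tensor power have a basis indexed by diagrams. In a diagram, each slot of the target is either paired with a dual slot of the target or joined to a slot of the source. We call the latter slots \emph{external}.

Let $S$ be the polynomial ring on the $\mu^c_{ab}=\mu^c_{ba}$ modulo the associativity equations, and let $\cA=S\oplus\bigoplus Sx_a$ be the resulting algebra. Hochschild cohomology is taken over $S$. The \emph{position} of a normalized cochain in $T\ot\Sigma_q$ is $q$.

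\begin{prop}\label{depth}
Fix $N\geq0$. If $\lambda$ is even and large, then in positions $\leq N$ we have $\HH^i(\cA,\cA\ot_S\cA)=0$ for all $i$, and $\HH^i(\cA,\cA)=0$ for $i\geq1$.
\end{prop}

\begin{proof}
Let $\Sigma$ be $\cA\ot_S\cA$, with variables $\mu,x,y$, or let $\Sigma=\cA$, with $y=x$. The complex is $T\ot\Sigma$ with differential $\sum\xi_ax_a-D_\mu+\sum\eta_ay_a$. It is $\GL(V)$-equivariant and splits into strands $(T_{j+q}\ot\Sigma_q)_q$. The center acts on strand $j$ with weight $j$.

\emph{Long strands.} Group the letters into pairs $(a_i,v_i)$ with $i\in I$. For $J\subseteq I$ let $\Sigma(J)$ be the ring built from the pairs in $J$, and set
\[
K(J)=\Sigma(J)\ot k[z_i:i\notin J]/(z_i^2).
\]
For $i\in J$ there is a surjection $K(J)\to K(J\setminus i)$. It sends $\mu^{v_i}_{a_iv_i}$ to $z_i$ and kills the other variables that involve $a_i$ or $v_i$. These maps commute, and give a complex
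\begin{equation}\label{cube}
0\to K(J)\to\bigoplus_iK(J\setminus i)\to\bigoplus_{i<i'}K(J\setminus\{i,i'\})\to\cdots.
\end{equation}
We claim that there is $s$, independent of $\lambda$, such that for $|J|>s$ this complex is exact at its first $N+2$ terms in polynomial degrees $\leq N+1$.

We use two facts from \cite[Theorem A and \S2]{CEFN}. Submodules of finitely generated FI-modules are finitely generated. Also, if $H$ is a finitely generated FI-module and $p$ is fixed, then the Koszul complex with terms $\bigoplus_{|J\setminus J'|=\bullet}H(J')$ has zero $p$-th homology for $|J|\gg0$.

The functor $J\mapsto\Sigma(J)_q^*$ is an FI-submodule of the dual of the space of degree $q$ polynomials, so it is finitely generated. Filter \eqref{cube} by degree in the $z_i$. For each monomial in the $z_i$, the graded piece is a shift to the right of the dual Koszul complex on the indices of $J$ not occurring in that monomial. At most $N+1$ indices occur, so the claim follows.

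Set $j_0=s+N+1$, and let $\alpha$ be a torus weight with $\alpha(v_i)>0$ for at least $j_0$ indices $i$. We show by induction on $|J|$ that $(T\ot K(J))_\alpha$ is exact in positions $\leq N$. For $|J|>s$ this follows from \eqref{cube} by dimension shifting.

Let $|J|\leq s$, and choose $N+1$ indices $i\notin J$ with $\alpha(v_i)>0$. Every word that occurs contains these $v_i$. After filtering by degree in $\Sigma(J)$, the differential is $-\sum z_iD_i$, where $D_i(v_i)=a_iv_i+v_ia_i$ and $D_i$ kills the other letters. Filter again by the sum, over the chosen $i$, of the number of letters $a_i$ preceding the first $v_i$. The leading term of $D_i$ inserts $a_i$ just before the first $v_i$, and these insertions act freely on words. Up to signs, the leading complex is therefore the tensor product of a graded vector space with $N+1$ complexes $k[a]\xrightarrow{a}k[a]$. It is exact in positions $\leq N$.

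An irreducible representation of central weight $j$ contains every weight with sum $j$ whose entries differ by at most one. If $j\geq j_0$ and $\lambda\geq2j_0$, one of these weights can serve as $\alpha$. Since $K(I)=\Sigma$, all strands $j\geq j_0$ are exact in positions $\leq N$.

\emph{Short strands.} For $j<j_0$ and positions $\leq N+1$, only boundedly many tensor factors occur, so for large $\lambda$ we may compute with diagrams. Regard $\mu$ as a vertex with two inputs and one output, and $x,y$ as vertices with one input. The \emph{leaves} are the letters of the word and the external inputs. Each component of a diagram is a tree rooted at $x$, at $y$ or at an external output, or else a cycle with trees attached.

The relations of $\Sigma$ are differences of diagrams. They reassociate trees, shorten cycles to length one, and merge all trees rooted at $x$, and likewise at $y$. So a basis is given by the partitions of the leaves into a block for $x$, a block for $y$ if $y\neq x$, a block for each external output, and a set of nonempty cycle blocks. The blocks for $x$ and $y$ may be empty.

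The differential adds a first letter in the $x$-block, doubles a letter within its block, or adds a last letter in the $y$-block. Let $m$ be the length of the initial run of letters in the $x$-block, and filter by the number of the remaining letters. The leading differential raises $m$ by one, with coefficient $1$ for even $m$ and $0$ for odd $m$. So it is exact. The only exception arises when $y=x$ and no letters remain. Then the two coefficients are interchanged, and the only cohomology is at $m=0$, which is in degree zero.
\end{proof}

We now fix $\lambda\geq36$, divisible by $6$, such that Proposition \ref{depth} holds with $N=12$.

Let $\Gamma$ be a finite quiver with no paths of length two, and fix $w\geq1$. Let $B$ be the universal $S$-algebra with an $\cA$-module structure on $M_i=B^w$ for each vertex $i$, and a derivation $\cA\to\Hom_B(M_i,M_j)$ for each arrow $i\to j$. For a representation $Z$ of $\Gamma$, these data make $M(Z)=\bigoplus Z_i\ot M_i$ into an $A_B$-module, and so define a family. Positions in Ext are read from the bar resolution, with all modules generated in degree zero.

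\begin{prop}\label{quiver}
If $w$ is large, then for all $Z,Z'$ we have, in positions $\leq10$,
\[
\Ext^*_{A_B}(M(Z),A_B)=0,\qquad \Ext^i_{A_B}(M(Z),M(Z'))\cong\Ext^i_\Gamma(Z,Z')\ot A_B(-i).
\]
\end{prop}

\begin{proof}
Let $\mathcal K=\ker(\cA\ot_S\cA\to\cA)$ be the target of the universal derivation. It is free on each side. Set $\cA_{ii}=\cA$, and $\cA_{ji}=\bigoplus_{i\to j}\mathcal K$ for $i\neq j$.

Apply the diagram description to $\prod_i\GL_w$ in degrees $\leq12$. A diagram is now a collection of open and closed strings of matrices. Modulo the defining relations, the strings from $i$ to $j$ span $\cA_{ji}$. The nonempty strings from $i$ to $i$ span the ideal $(x)$ of $\cA$, and so do the nonempty closed strings at $i$. Hence $B$ is $S$-free in these degrees.

For $\Hom_B(M_i,B)$ there is one additional slot, and the string ending there shows that this module is $\cA$-free in these degrees. For $\Hom_B(M_i,M_j)$ there are two additional slots. The diagrams in which one string joins them give $\cA_{ji}\ot_SB$. In the other diagrams the two actions of $\cA$ are on different strings, so they give a free bimodule.

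Proposition \ref{depth} now gives the first assertion. It also shows that $\HH^*(\cA,\mathcal K)$ is $\cA(-1)$ in degree one, generated by the universal derivation. So $\Ext^*(M_i,M_j)$ consists of $A_B$ in degree zero if $i=j$, and of one copy of $A_B(-1)$ in degree one for each arrow $i\to j$. Filter $M(Z)$ and $M(Z')$ by their parts at the sinks. Then $\Ext^*(M(Z),M(Z'))$ is computed by
\[
\bigoplus_i\Hom(Z_i,Z_i')\ot A_B\to\bigoplus_{i\to j}\Hom(Z_i,Z'_j)\ot A_B(-1),
\]
which is the standard complex for $\Ext_\Gamma(Z,Z')$ tensored with $A_B$.
\end{proof}

\begin{proof}[Proof of \ref{A}]
Part (i) is Proposition \ref{quiver} for the quiver with one vertex, with $w=n$ and $Z=k$.

\emph{Some deep families.} If $M$ is the module of a family, so is its syzygy $\Omega M=\ker(A_B\ot_BM\to M)$, at $\lambda$ times the level. If $\Ext^*(M,A_B)=0$ in positions $\leq10$, then the long exact sequences give
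\[
\Ext^{i+j}(M,\Omega^{j'}M')\cong\Ext^{i+j-j'}(M,M')\quad\text{in positions }\leq9.
\]
For a family with module $\bigoplus\Omega^{j_s}M_s$ we may compute $\Theta^{\geq1}$ from the resolutions of the $M_s$, shifted by $j_s$. This replaces $E\ot G$ by a complex $\widetilde E\ot G$ that extends into negative degrees. We use the following families, where the multiplicity $e$ is chosen to give level $n$. All cohomology is described in positions $\leq8$.

Let $\mathsf S_j$ have base $B=\cA$ and module $(\Omega^jM_0)^e$, where $M_0$ is the $A_B=\cA\ot_S\cA$-module $\cA$. By Proposition \ref{depth}, $\widetilde E\ot B$ is exact for $r$. For $t$ its cohomology is $B^{e^2}$, in degree zero. We have $\dim\widetilde E^i=g^i$ for $i>-j$. At $i=-j$ equality holds for $t$, while $\dim\widetilde E^{-j}>g^{-j}$ for $r$.

Let $\Gamma$ be the quiver $0\to1\leftleftarrows2$. Let $Z'$ be the simple at $0$, and let $Z''$ be the indecomposable Kronecker representation with dimension vector $(0,c,c-1)$. Both have only scalar endomorphisms and no self-extensions. The only nonzero Hom or Ext group between them is $\Ext^1(Z',Z'')=k^c$. Let $\mathsf K_c$ be the family with module $(\Omega^{10}M(Z')\oplus\Omega^8M(Z''))^e$. Its base does not depend on $c$. By Proposition \ref{quiver}, $\widetilde E\ot B$ is exact for $r$. For $t$ its cohomology is $A_B^{2e^2}$ in degree $0$ and $A_B(-1)^{ce^2}$ in degree $-1$.

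All these families are deep.

\emph{Some pieces.} For a deep family, $B_{\leq m}$ is a piece for $1\leq m\leq7$, and it is killed by $\fB_6$ if $m\leq5$.

Next let $H=B_{\geq s}$ with $s\in\{1,2\}$. In degrees $\geq1$ and positions $\leq8$, the only cohomology of $E\ot H$ is the space $\mathcal Z$ of cycles in position $s$. It is resolved by the earlier terms of $E\ot B$. For $s+2\leq m\leq s+5$ set
\[
H\{m\}=H_{\leq m}\times_{H_s}(H_s\ot B_{\leq1}).
\]
Since $E^i\to E^{i+1}\ot B_1$ is injective for $i\geq1$, we have for $i\geq1$
\begin{equation}\label{link}
\Theta^i([H\{m\}])=\mathrm H^i(E\ot H_{\leq m})_m\oplus\coker(\mathcal Z^{i-1}\to E^i\ot H_s\ot B_1),
\end{equation}
and the last map is injective for $i\geq2$. So $H\{m\}$ is a piece killed by $\fB_6$, with $G'=H_m\oplus(H_s\ot B_1)$. For $i\geq4$, $\dim\mathcal Z^{i-1}$ is a fixed multiple of $g^{i}$. Hence $B_{\geq2}\{m\}$ and $B_{\leq m}$ have the same defects in degrees $\geq4$. Write $G(m)$ for $B_{\leq m}$ if $m\leq5$, and for $B_{\geq2}\{m\}$ if $m=6,7$.

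For $\mathsf S_8$ we also take $H=\ker(B\ot B_1\to B)$, which starts in degree $s=2$. Let $\overline E=\widetilde E$ for $r$. For $t$ let $\overline E$ be $\widetilde E$ modulo the $e^2$ cycles in degree and position zero. Then $\overline E\ot B$ is exact in positions $\leq8$. So in these positions the cohomology of $\overline E\ot H$ in degree $i$ is $\overline E^{i-2}$, in position two, embedded by the products $\partial_\ell\partial_{\ell'}$. Replacing $\widetilde E$ by $\overline E$ does not affect cohomology in degrees $\geq1$. Thus \eqref{link} applies again, and $G^\circ(m)=H\{m\}$ is a piece for $4\leq m\leq7$.

\emph{Their defects.} Let $h^i_q$ be the dimension of the cohomology of $\widetilde E\ot H$ in degree $i$ and position $q$, where now $H=B$ is also allowed. Euler characteristics give, for $i\geq1$,
\[
\dim\mathrm H^i(E\ot H_{\leq m})_m=\sum_{q\leq m}(-1)^{m-q}\dim\widetilde E^{i-m+q}\dim H_q-\sum_{q<m}(-1)^{m-q}h_q^{i-m+q}.
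\]
The same formula holds with $\overline E$. For the pieces listed below it shows that the defects lie in the space $\mathbb Q^7\times\mathbb Q^5$ with coordinates $\delta_t^1,\dots,\delta_t^7$ and $\delta^2_r,\dots,\delta_r^6$. It also gives the following information.
\begin{enumerate}[\rm(a)]
\item For $\mathsf S_8$ and $1\leq m\leq7$, the piece $G(m)$ has $\delta_r=0$. Its last nonzero $t$-defect is $\delta_t^m=(-1)^{m+1}e^2$.
\item For $\mathsf S_8$ and $4\leq m\leq7$, the piece $G^\circ(m)$ has $\delta_r=0$. Its last nonzero $t$-defect is $\delta^m_t=(-1)^me^2$, which comes from the term $-(-1)^m\dim\overline E^{i-m}$.
\item For $\mathsf K_c$ and $3\leq m\leq5$, the piece $G(m)$ has $\delta_r=0$ and
\[
\delta_t^i=(-1)^ie^2\big(c\dim(A_B)_{m-i-2}-2\dim(A_B)_{m-i}\big).
\]
As $c\to\infty$, the vector $\delta_t/(ce^2)$ tends to one whose last nonzero entry is $(-1)^m$, in degree $m-2$.
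\item For $\mathsf S_j$ with $j\in\{0,1\}$ and $2\leq m-j\leq6$, the last nonzero $r$-defect of $G(m)$ is in degree $m-j$ and has sign $(-1)^m$.
\end{enumerate}
Among the vectors in (a), (b) and the limits in (c), each degree $1,\dots,7$ occurs as the last degree with both signs. So these vectors positively span $\mathbb Q^7$. Positive spanning is an open condition, and the vectors in (a) and (b) depend on $n$ only through a positive factor. We can therefore fix $c$ so large that (a), (b) and (c) positively span $\mathbb Q^7\times0$. With (d) they positively span $\mathbb Q^7\times\mathbb Q^5$. Let $n_*$ be a large common multiple of the levels of these families for $e=1$.

Part (iii) follows by clearing denominators in the defects and the rank. For (ii), consider the pieces $\fB_{\geq1}\{6\}$ and $\fB_{\leq2}$ of the universal family, whose defects lie in the same space. By \eqref{link}, their direct sum has the defects of $\fB_{\leq6}$ in degrees $\geq2$, and the same rank modulo $\mathbb Z$; the terms $\dim\mathcal Z^{i-1}$ cancel. By positive spanning, some direct sum of our pieces that includes these two has no defects and has integer rank. Deleting one copy of each of the two gives $G$.
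\end{proof}

To prove \ref{B} we treat its requirements one at a time, with special parameters for each, and then combine the solutions.

\begin{chunk}(\textbf{Tests})\label{tests}
A \emph{test} $\Phi$ is one of the following:
\begin{enumerate}[\rm(T1)]
\item $t^i$ or $r^i$ for a single $i\geq2$;
\item the sequence $(t^i)$ or $(r^i)$ for $i$ of a fixed parity, with finitely many $i$ ignored;
\item the sequence of spaces $t^1$ at the levels $nm$, $m\geq1$, modulo sequences of bounded dimension.
\end{enumerate}
For each test we will fix $X_1,X_2$. A presentation $f$ of the zero host is \emph{acyclic} if $\Phi(f)$ is invertible. Let $\cC$ be the additive $k$-linear category, on the values of $\Phi$ at sums of sources and blocks, generated by the maps $\Phi(f)$ for attachments $f$ to sums of blocks and by the inverses of the acyclic ones. Define $\cC_1$ in the same way without using $\Pi_2,Q_2,Q'$.

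Every morphism $\alpha$ of $\cC$ from sources to blocks has the form $v+wf^{-1}u$, where $u,v,w$ are attachments and $f$ is acyclic. Indeed, this form is preserved by sums. It is also preserved by composites $\alpha_2f^{-1}\alpha_1$, for which one uses a triangular matrix with diagonal $f_1,f,f_2$. The attachment
\begin{equation}\label{cramer}
\begin{pmatrix}v&w\\-u&f\end{pmatrix}
\end{equation}
has the same kernel and cokernel as $\alpha$. This remains true when some of the target blocks are mapped onto the rim of a host. So we may use morphisms of $\cC$ to build presentations, at the cost of adding an acyclic shape.

In particular, if $\alpha$ is invertible, then $\alpha^{-1}$ lies in $\cC$, and the shape of $\alpha$ is a difference of acyclic shapes. The same statements hold for $\cC_1$.
\end{chunk}

Let $\Lambda$ be the lattice of shapes $(\pi,q,p;0,0,0)$ with $\lambda\mid\pi+p$. We abbreviate such a shape to $(\pi,q,p)$. In degrees $\geq2$, write $\Theta(P)=k^e\ot T$ and $\Theta(P')=k^e\ot T[-1]$. Here $k^e=\End(U)$ for $t$, while for $r$ we have $k^e=\fs\ot U$ and the grading is shifted by one.

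\begin{lem}\label{one}
For each of $r$ and $t$ there is $X_1$ such that, in all degrees $i\geq2$ simultaneously, $\cC_1$ contains the maps $Z\ot\xi_c$, $Z\ot\eta_c$ and $Z\ot D$ from $\Theta(P')$ to $\Theta(P)$, for all $Z\in\End(k^e)$, all letters $c$ and all $D\in\fd$. For $t$, the acyclic shapes in $\Lambda$ include $\gamma$ and generate $\Lambda$ as a group. For $r$, they include $(0,0,\lambda)$, $(1,0,\lambda-1)$, $(\lambda,0,0)$ and $(\lambda,\lambda^2-1,0)$.
\end{lem}

\begin{proof}
\emph{The case of $t$.} Let $z$ be the permutation matrix of an $n$-cycle, and let $z',z''$ generate the algebra $\End(U)$. Index the letters $b=4,\dots,27$ by the pairs $(l,j)$ with $1\leq l\leq3$ and $1\leq j\leq8$. Let $X_1$ be the identity, except for the entries
\[
X_{lb}=\varepsilon z^j\ \text{ for }b=(l,j),\qquad X_{28,29}=z',\qquad X_{28,30}=z''.
\]
Attach $x_4,\dots,x_{27}$ and $y_{28},\dots,y_\lambda$ to $\Pi_1$. By \eqref{xy} these reduce $(E^i)^\lambda$ to its first three coordinates $E^i\ot k^3$, and $y_b(\varphi)$ becomes $-\varepsilon\varphi z^j\ot e_l$.

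Write $V=k^3\ot V'$, with the first three letters spanning $k^3\ot v_1'$. Let $\omega_0,\dots,\omega_8$ be an orthonormal basis of $k^3\ot k^3$ consisting of unitary matrices divided by $\sqrt3$, where $\omega_0$ comes from the identity. The vectors $v=\omega_j\ot v'_s=\sum v_{lc}\,e_l\ot c$ form an orthonormal basis of $k^3\ot V$. For each $v$ take a diagonal matrix $Y_v$, with $Y_v=1$ if $j=0$, and consider the map
\begin{equation}\label{bell}
(E^{i-1})^{3\lambda}\to E^i\ot k^3,\qquad(\varphi_v)\mapsto\sum_{v,l,c}v_{lc}\,(\xi_c\varphi_vY_v+Y_v\eta_c\varphi_v)z^{j}\ot e_l.
\end{equation}
Up to a scalar and terms divisible by $\varepsilon$, its column for $\omega_0\ot v_1'$ is the map induced by the first map in \eqref{Pi}. For $\varepsilon\neq0$ the other $3\lambda-1$ columns are realized by cells. We show that \eqref{bell} is bijective for all $i\geq2$ and very general $Y_v$. For very general $\varepsilon$, this gives the first equality in \eqref{Pi} and an acyclic presentation $f$ of shape $\gamma$.

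The map \eqref{bell} preserves the rows of the matrices $\varphi_v\in\End(U)\ot T_{i-1}$, so we may treat each row $p$ with its own choice of the $Y_v$. Let $Y_v$ be the matrix unit $e_{pp}$ for $j\neq0$. On row $p$ the map is $J_\xi\chi+J_\eta$. Here $\chi(\varphi_v)=(\varphi_vY_v)$ is an orthogonal projection, and $J_\xi,J_\eta$ are unitary. If $\varphi$ is in the kernel, then $\chi\varphi=\varphi$, by comparison of norms.

Each column $\psi\in k^3\ot T_i$ of $J_\xi\varphi=-J_\eta\varphi$ now involves only $\omega_0$ and at most one other $\omega_j$. So $\psi$ is fixed by two orthogonal projections onto the span of $\omega_0,\omega_j$. The first acts on $k^3$ and the $k^3$-factor of the first letter. The second acts on $k^3$ and the $k^3$-factor of the last letter. As $i\geq2$, their product is given by a $2\times2$ block matrix whose blocks have norm $1/3$, so it has norm at most $2/3$. Hence $\psi=0$, as required.

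By \eqref{xy}, the components of $f^{-1}x_{29}$ at the sources $y_{29}$ and $y_{28}$ are $\varphi\mapsto\varphi$ and $\varphi\mapsto\varphi z'$. The map $x_{30}$ gives $z''$ in the same way. So $\cC_1$ contains an isomorphism $t(Q_1)\cong t(P)$ and all right multiplications on $t(P)$.

The cell for $\omega_0\ot v_2'$ shows that $(\partial_{1\ot c})_c$ has a left inverse in $\cC_1$. Since this map commutes with right multiplications, $\cC_1$ contains these on $t(P')$ too. If $Z_1Z_2=0$, then
\[
\partial_{1\ot c}(\varphi)Z_1YZ_2-\partial_{Y\ot c}(\varphi Z_1)Z_2=\eta_c\varphi Z_1YZ_2,
\]
and such products $Z_1YZ_2$ span $\End(U)$. So $\cC_1$ contains $\eta_c$, then $\xi_c$, and then all maps $\varphi\mapsto Y\eta_c\varphi Z$. The map $(\eta_c)\colon t(P')^\lambda\to t(P)$ is invertible and $\partial_D=-D$, so the first assertion follows. The group generated by the acyclic shapes contains $\gamma$, $(0,1,0)$ and $(0,0,\lambda)$, so it is $\Lambda$.

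\emph{The case of $r$.} Take $X_1=1$. The map $(\eta_c)\colon r(P')^\lambda\to r(P)$ is invertible, which gives the shape $(0,0,\lambda)$. Attaching $y_2,\dots,y_\lambda$ to $\Pi_1$, together with the cells $(1\ot c)\ot y_1$ for $c\geq2$, gives the shape $(1,0,\lambda-1)$.

Set $H=r^{i-1}(Q_1)$. Splitting off the first letter gives $r^i(Q_1)=V\ot H$ and $r^i(\Pi_1)=\fs\ot H$, and $x_b$ acts by $v\mapsto v\ot x_b$. The traceless tensors in $V^*\ot k^\lambda$ give an isomorphism $V^{\lambda^2-1}\to\fs^\lambda$. This is the shape $(\lambda,\lambda^2-1,0)$. Exchanging $x$ and $y$ gives $(\lambda,0,0)$.

Suppose subspaces $V_0\subseteq V$ and $\fs_0\subseteq\fs$ are preserved by the entries of this isomorphism and of its inverse. Then $(\lambda^2-1)\dim V_0=\lambda\dim\fs_0$, so both are zero or both are the whole space. By Burnside's theorem, $\cC_1$ contains $\End(\fs)\ot1$ on $r(\Pi_1)$. The maps $y_2$ and $\eta_1$ have left inverses in $\cC_1$ and commute with $\End(\fs)$. So $\cC_1$ contains $\End(\fs)\ot1$ on $r(P)$ and $r(P')$, and hence all $Z\ot\eta_c$.

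Now let $a,b,c$ be distinct letters, and let $\mu^c_{aa}=1$ be the only nonzero constant of $D$. By \eqref{rD}, the entry of $\partial_D$ from $b\ot x_a$ to $a\ot x_c$ is $\xi_b$. So $\cC_1$ contains all $Z\ot\xi_b$. Using \eqref{rD} once more, it contains all $Z\ot D$.
\end{proof}

Say that a presentation $f$ of a host \emph{solves} $\Phi$ if $\Phi(f)$ is surjective.

\begin{lem}\label{two}
Let $\Phi$ be of type {\rm(T1)} or {\rm(T2)}, and let $X_1$ be as in Lemma \ref{one}. There is $X_2$ such that:
\begin{enumerate}[\rm(i)]
\item there are acyclic shapes with $(\pi_2,q_2,q')$ equal to each of $(1,0,0)$, $(1,1,0)$ and $(1,0,1)$;
\item the acyclic shapes in $\Lambda$ generate $\Lambda$ as a group;
\item every host has a presentation that solves $\Phi$.
\end{enumerate}
\end{lem}

\begin{proof}
\emph{Local operators.} Identify $T[-m]$ with the summand $\eta_1^mT$ of $T$. Let $\cB$ be the category of finite sums of the $T[-m]$, $m\geq0$, generated by the $\xi_c$, the $\eta_c$, the $D\in\fd$ and their adjoints. Call a morphism \emph{local} if it is generated without the $D$ and $D^*$. The parity of $i$ is fixed, so all signs are constants.

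By Lemma \ref{one}, $\cC_1$ contains the operators $\eta_a\eta_b^*$ on the last letter, the cyclic rotation $\sum\xi_a\eta_a^*$, and its inverse. So it contains all local morphisms. For (T1) it therefore contains all linear maps. The operators $D\xi_a+\xi_aD$ and $D^*\xi_a+\xi_aD^*$ are local. Hence, if $\cC$ contains one shift of $D$ or of $D^*$, it contains all shifts.

We will use the following splitting principle. Let $0\to C_s\to\dots\to C_0$ be an exact complex whose maps $\partial$ and their adjoints lie in $\cC$. Assume its cokernel $H$ has dimension $\nu\dim\Phi(P')$ for an integer $\nu$. The operators $\partial^*\partial+\partial\partial^*$ on $C_1,\dots,C_s$ are invertible, and their inverses lie in $\cC$ by \ref{tests}. So the complex splits in $\cC$. Since $T[-m]\cong T[-m-1]^\lambda$, there is then an integer $a$ and a morphism of $\cC$
\begin{equation}\label{split}
\Phi(P')^\nu\oplus\Phi(P)^a\to C_0\oplus\Phi(P)^a\quad\text{inducing an isomorphism onto }H\oplus\Phi(P)^a.
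\end{equation}
The same holds with $\cC_1$ in place of $\cC$.

\emph{The choice of $X_2$.} For (T1) take $X_2$ very general. For (T2) write $U=V\oplus U''$, and choose independent vectors $u_D\in U''$, where $D$ runs through a real basis of $\fd$. Let $X_2$ be the identity on $U''\ot V$, and set
\[
X_2(b\ot a)=-a\ot b+\sum_Du_D\ot D^*(ba).
\]
With its operators $\xi,\theta$, the space $W$ is then an extension of $T_{\geq1}$ by copies of $T$, each with its operators $\xi,\eta$. The observation in \ref{blocks} shows that \eqref{star} holds for $i\geq2$.

Moreover $\Psi=\Xi\rho$, where $\rho$ is the signed reversal of words, which exchanges $\xi$ with $\eta$ and commutes with $\fd$. The map $\Xi$ is the identity on $U''\ot T$, and
\[
\Xi(b\ot a_1\cdots a_j)=(-1)^ja_j\ot ba_1\cdots a_{j-1}+\sum_Du_D\ot D^*(ba_1\cdots a_j).
\]
So $\Xi$ and $\Xi^{-1}$ lie in $\cB$, and conjugation by $\Psi$ preserves $\cB$.

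\emph{Proof of {\rm(i)} and {\rm(ii)}.} The descriptions $t^i(Q_2)=\Hom(U,W_i)$ and $r^i(Q_2)=\fs\ot W_{i-1}$ identify $\Phi(Q_2)$ with $\Phi(P)$, and $\Phi(Q')$ with $\Phi(P')$. Under these identifications the $\partial^{X_2}_b$ are local, and each $x_b$ lifts to a local map into $\Phi(P)^\lambda$.

Attach to $\Pi_2$ either nothing, or the source $x_3$, or the cell $Q'$ that induces $x_3\partial_1^{X_2}+x_4\partial_2^{X_2}$. By \eqref{star} and \eqref{Pi}, each of these attachments is injective on $\Phi$, and its cokernel is that of an injective local map into $\Phi(P)^\lambda$. By \eqref{split} and \eqref{cramer} for $\cC_1$, each extends to an acyclic presentation with no further $\Pi_2,Q_2,Q'$. This proves (i).

The inverses of these presentations give retractions from $\Phi(\Pi_2)$ onto $\Phi(Q_2)$ and $\Phi(Q')$. Composing them with the local lifts shows that the identifications $\Phi(P)\to\Phi(Q_2)$ and $\Phi(P')\to\Phi(Q')$ lie in $\cC$. By \ref{tests}, so does the inverse of the first. For $r$, the same argument applied to $\Pi_1$ gives an isomorphism $\Phi(Q_1)\cong\Phi(P)$ in $\cC_1$. With Lemma \ref{one} this proves (ii).

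\emph{Proof of {\rm(iii)}.} For (T1), the space $\Phi(N)$ is generated by the rim and has dimension $\nu\dim\Phi(P')$. All linear maps are available, so \eqref{cramer} applies.

For (T2), we first show that $\cB\subseteq\cC$. Set $\zeta=\Psi Y\eta_c\Psi^{-1}=\Xi Y\xi_c\Xi^{-1}$. The operator $\partial^{X_2}_{Y\ot c}$ lies in $\cC$. It is $\varphi\mapsto\zeta\varphi+\theta_c\varphi Y$ for $t$, and $-1\ot\zeta$ for $r$. Hence the entries of $\zeta$ lie in $\cC$. If $Y$ sends a vector $u\in U''$ to $b\in V$, then the entry of $\zeta$ from $u$ to $u_D$ is $D^*\xi_b\xi_c$. This differs from $\xi_b\xi_cD^*$ by a local map. So $D^*$ lies in $\cC$, and $\cB\subseteq\cC$.

By \ref{pieces} and \ref{core}, the space $\Phi(N)$ has a finite resolution in $\cB$ that begins with $\Phi$ of the rim. Since $\cB$ is closed under adjoints, \eqref{split} and \eqref{cramer} give the required presentation.
\end{proof}

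\begin{lem}\label{three}
For the test {\rm(T3)} there are $X_1=X_2$ such that parts {\rm(i)} and {\rm(ii)} of Lemma \ref{two} hold, and such that the shapes $(0,0,\lambda)$ and $(1,j,\lambda-1)$, $0\leq j\leq\lambda-2$, are acyclic. Every host as in \ref{B}{\rm(ii)} has a presentation with a zero cell $P'$ that solves this test.
\end{lem}

\begin{proof}
Write $U=U_0\ot k^m$ with $\dim U_0=n$. Let $J_1,J_2,J_3$ be the spin matrices of an irreducible action of $\mathfrak{sl}_2$ on $U$. Let $\sigma_1,\sigma_2,\sigma_3$ be the Pauli matrices, and set $\Delta=\sum J_s\ot\sigma_s$. On the tensor product of the representation of spin $l>0$ with $k^2$, such an operator has eigenvalues $l$ and $-l-1$. So $\Delta$ is invertible. The only spin zero summand of $\End(U)$ is the scalars, so the map
\[
(\varphi_1,\varphi_2)\mapsto\sum_{a,c=1}^2[\varphi_a,\Delta_{ac}]\ot c
\]
has a kernel of dimension two. Using it on each pair of letters gives $\ell_1,\dots,\ell_\lambda\in\End(U)\ot V$ such that $(\partial_{\ell_a})\colon\Phi(P')^\lambda\to\Phi(P)$ is invertible for (T3). This is the shape $(0,0,\lambda)$.

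Let $X_1=X_2$ be $\Delta$ on the letters $1,2$ and the identity on the others, except that $X_{56}=z'$ and $X_{57}=z''$ generate $\End(U_0)\ot1$. Since $\theta_3=\eta_3$ and $\theta_4=\eta_4$, the mirror image of the observation in \ref{blocks} gives \eqref{Pi} for $t^1$.

Attach to $\Pi_s$ the sources $y_2,\dots,y_\lambda$ and the cells $\ell_a\ot y_1$ for $a\geq2$. This is acyclic, because $\theta_1$ corresponds to $\ell_1$. By \eqref{xy} it stays acyclic when $y_3,\dots,y_{j+2}$ are replaced by $x_3,\dots,x_{j+2}$. It also stays acyclic when $y_3$ is replaced by the $\lambda$ cells $\ell_a\ot y_3$. Among these we may replace $\ell_3\ot y_3$ by the cell $Q'$ given by $\ell_3\ot x_3$, which induces the same map up to sign. This gives all the required shapes.

As in Lemma \ref{one}, the maps $x_6,x_7$ show that $\cC$ contains right multiplication by $\End(U_0)$ on $\Phi(P)$. The maps $\varphi\mapsto[\varphi,Y]Z$ span all endomorphisms of $\End(U_0)$ that kill the identity. So $\cC$ contains the tensor product of $1_{\End(k^m)}$ with any linear map $\End(U_0)/k\to\End(U_0)\ot V$.

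At level $n$ we have $\dim t^1(N)\leq(\nu-1)(n^2-1)$. Hence $\nu-1$ copies of $\End(U_0)/k$ can be mapped to $t^1$ of the rim so as to cover $t^1(N)$. Tensor with $\End(k^m)$, add one zero cell, and apply \eqref{cramer}.
\end{proof}

\begin{proof}[Proof of \ref{B}]
By Lemma \ref{two}, the four tests of type (T2) have solutions. These are surjective in their respective degrees from some $i_0$ on. Take also solutions of the tests of type (T1) with $2\leq i<i_0$. In case (ii), take also the solution from Lemma \ref{three}. We now have finitely many tests $\Phi$, each with a solution of some shape $\sigma_\Phi$. A solution remains one when a $\Phi$-acyclic presentation is added to it.

The vectors $(1,0,0)$, $(1,1,0)$ and $(1,0,1)$ form a basis of $\mathbb Z^3$. So by adding acyclic shapes we can give all $\sigma_\Phi$ the same last three coordinates, with $q_2$ as large as we wish. The rank condition then shows that their differences lie in $\Lambda$.

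By Lemma \ref{one}, the shapes in $\Lambda$ that are acyclic for all $t^i$ with $i\geq2$ generate $\Lambda$ and include $\gamma$. Hence there is one shape $\sigma$ such that our tests for $t$ of types (T1) and (T2) all have solutions of shape $\sigma+h\gamma$, for every $h\geq0$.

For each remaining test, finitely many acyclic shapes generate $\Lambda$ and span a cone with $\gamma$ in its interior. This follows from the lists in Lemmas \ref{one} and \ref{three}, since $0<24<\lambda-2$ and $3\lambda-1>\lambda-1$. A finitely generated monoid that generates a lattice contains a translate of the set of lattice points of its cone. So $\sigma+h\gamma-\sigma_\Phi$ is $\Phi$-acyclic for all large $h$.

Thus, for large $h$, all our tests have solutions of shape $\sigma+h\gamma$. This proves (ii), and (i) follows from \ref{pres}.
\end{proof}

\begin{thebibliography}{99}
\bibitem{Ar} T. Araya, \emph{The Auslander--Reiten conjecture for Gorenstein rings}, Proc. Amer. Math. Soc. 137 (2009).
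\bibitem{ADS} M. Auslander, S. Ding and \O. Solberg, \emph{Liftings and weak liftings of modules}, J. Algebra 156 (1993).
\bibitem{AR} M. Auslander and I. Reiten, \emph{On a generalized version of the Nakayama conjecture}, Proc. Amer. Math. Soc. 52 (1975).
\bibitem{CKLM} O. Celikbas, T. Kobayashi, B. Laverty and H. Matsui, \emph{Depth formula for modules of finite reducing projective dimension}, arXiv:2312.06996.
\bibitem{CGI} L. W. Christensen, A. Gerko and S. B. Iyengar, \emph{Some non-principal rigid ideals in Gorenstein domains of dimension one}, arXiv:2608.21666.
\bibitem{CH} L. W. Christensen and H. Holm, \emph{Algebras that satisfy Auslander's condition on vanishing of cohomology}, Math. Z. 265 (2010).
\bibitem{CEFN} T. Church, J. S. Ellenberg, B. Farb and R. Nagpal, \emph{FI-modules over Noetherian rings}, Geom. Topol. 18 (2014).
\bibitem{Co} P. M. Cohn, \emph{Free rings and their relations}, 2nd ed., Academic Press, 1985.
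\bibitem{Do} V. Dotsenko, \emph{Stable homology of Lie algebras of derivations and homotopy invariants of wheeled operads}, arXiv:2311.18594.
\bibitem{GP} H. Grosse and P. Pre\v snajder, \emph{The Dirac operator on the fuzzy sphere}, Lett. Math. Phys. 33 (1995).
\bibitem{HL} C. Huneke and G. J. Leuschke, \emph{On a conjecture of Auslander and Reiten}, J. Algebra 275 (2004).
\bibitem{HSV} C. Huneke, L. M. \c Sega and A. N. Vraciu, \emph{Vanishing of Ext and Tor over some Cohen--Macaulay local rings}, Illinois J. Math. 48 (2004).
\bibitem{JS} D. A. Jorgensen and L. M. \c Sega, \emph{Nonvanishing cohomology and classes of Gorenstein rings}, Adv. Math. 188 (2004).
\bibitem{Ki} K. Kimura, \emph{Auslander--Reiten conjecture for normal rings}, arXiv preprint, 2023.
\bibitem{KLOT} K. Kimura, J. Lyle, Y. Otake and R. Takahashi, \emph{On the vanishing of Ext modules over a local unique factorization domain with an isolated singularity}, arXiv preprint, 2023.
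\bibitem{Ko} K. Koike, \emph{On the decomposition of tensor products of the representations of the classical groups: by means of the universal characters}, Adv. Math. 74 (1989).
\bibitem{LQ} J.-L. Loday and D. Quillen, \emph{Cyclic homology and the Lie algebra homology of matrices}, Comment. Math. Helv. 59 (1984).
\bibitem{Ly} J. Lyle, \emph{On the totally acyclic condition and the Auslander--Reiten conjecture}, arXiv:2610.00022.
\bibitem{OA} OpenAI, \emph{An explicit counterexample to the Auslander--Reiten conjecture}, preprint, September 23, 2026, github.com/openai/math.
\bibitem{Ph} S. Pham, \emph{A counterexample to the Huneke--Wiegand conjecture}, arXiv:2609.07615.
\bibitem{Pr} C. Procesi, \emph{The invariant theory of $n\times n$ matrices}, Adv. Math. 19 (1976).
\end{thebibliography}

\end{document}
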